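\documentclass{amsart}

\title{The exceptional set for sums of a prime and a product of two primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{conj}{Conjecture}
\newtheorem{Cor}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\mi}{\mathfrak{m}}
\begin{document}
\begin{abstract}
We show that the number of even integers up to $X$ which are not the sum of a
prime and a product of exactly two primes is bounded by a power of $\log X$.
The proof uses a zero-free half-plane for Dirichlet $L$-functions, and rests on
an estimate for the equation $N=p+bp'$ on average over an arbitrary set of
integers $N$.
\end{abstract}

\maketitle

\section{Introduction and Results}
The subject of this paper is the weighted number
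\[
G(N;b)=\sum_{m+bn=N}\Lambda(m)\Lambda(n)
\]
of ways to write $N$ as $p+bp'$ with primes $p,p'$. For $b=1$ this is the
Goldbach function. Hardy and Littlewood \cite{HL3} predicted that for fixed $b$
the difference
\[
\Delta(N;b)=G(N;b)-\Sing(N;b)\frac{N}{b}
\]
is $o(N)$. Here $\Sing(N;b)=\Sing(bN)$ if $(b,N)=1$, $\Sing(N;b)=0$ otherwise,
and
\[
\Sing(N)=\prod_{p\nmid N}\Big(1-\frac{1}{(p-1)^2}\Big)
\prod_{p\mid N}\Big(1+\frac{1}{p-1}\Big).
\]

As single values of $G$ are out of reach, one averages over $N$. The average of
$G(N;1)$ over an initial segment and the associated Dirichlet series were
related to the zeros of $\zeta$ by Fujii \cite{Fu}, by Egami and Matsumoto
\cite{EgMat}, and by Bhowmik and Schlage-Puchta \cite{BSP1,BSP2}, who used the
circle method for this purpose. Very short averages can be handled when the set
of $N$ has a known structure. Under the Riemann hypothesis every interval
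$[X,X+C\log^2X]$ contains a sum of two primes (see \cite{MV,Pintz}); for related
results on short intervals and sparse sequences see \cite{KPP,BP}. To count
exceptions, however, one must average over a set of which nothing is known, and
then the set has to be far larger.

For $\frac12\le\theta<1$ let $H(\theta)$ be the statement that no Dirichlet
$L$-function, including $\zeta$, vanishes in the half-plane $\Re s>\theta$. The
statement $H(7/8)$ is proved in \cite{OA1}. The statement $H(1/2)$ is the
generalized Riemann hypothesis, of which a formally verified proof has been
announced \cite{Alp}. We keep $\theta$ as a parameter to make clear what is used
where. Refining the work of Hardy and Littlewood \cite{HL5}, Goldston
\cite{Gold} and Li and Liu \cite{LL} proved the first and the second of the
following bounds, respectively.

\begin{theo}
Let $E(X)$ be the number of even $N\le X$ which are not a sum of two primes. If
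$H(1/2)$ holds, then $E(X)\ll X^{1/2}\log^3X$. If $H(\theta)$ holds for some
$\theta<11/12$, then $E(X)\ll X^{1/2}\log^{100}X$.
\end{theo}

Chen \cite{Chen} showed that for every large even $N$ there is a prime $p$ such
that $N-p$ has either one or two prime factors. Because of the parity problem,
the sieve cannot guarantee either of the two cases separately. The first case is
Goldbach's conjecture. For the second, let $R(N)$ be the number of primes $p<N$
such that $N-p$ is a product of exactly two primes. Summing the prediction of
Hardy and Littlewood over primes $b$ leads to the following.

\begin{conj}
\label{Con:E2}
As $N\to\infty$ through even integers,
\[
R(N)\sim\Sing(N)\frac{N\log\log N}{\log^2N}.
\]
In particular $R(N)>0$ for all large even $N$.
\end{conj}

It was recently shown that $p-1$ has an even number of prime factors for
infinitely many $p$ \cite{OA2}. For exactly two factors, however, we know of no
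published bound for the number of even $N\le X$ with $R(N)=0$ that is smaller
than a power of $X$. We prove that a power of $\log X$ suffices. We also obtain
such a bound for almost all members of a family of binary equations.

\begin{theo}
\label{thm:Main}
Suppose that $H(\theta)$ holds, and let $\epsilon>0$.
\begin{enumerate}
\item Put $\kappa=7/(2-2\theta)$. All but
$\mathcal{O}((\log X)^{\kappa+3+\epsilon})$ even integers $N\le X$ can be
written as
\[
N=p_1+p_2p_3,\qquad p_2\le(\log N)^{\kappa+\epsilon},
\]
with primes $p_1,p_2,p_3$.
\item If $\theta=1/2$, the same is true with $\kappa=4$. Thus there are only
$\mathcal{O}((\log X)^{7+\epsilon})$ exceptions.
\item For all but $\mathcal{O}(X^\epsilon)$ even integers $N\le X$ we have
\[
R(N)=\Sing(N)\frac{N}{\log^2N}\big(\log\log N+\mathcal{O}(\log\log\log N)\big).
\]
\item Let $\theta=1/2$ and $A=(\log X)^{3+\epsilon}$. Consider the pairs $(b,r)$
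with $b\in(A,2A]$ prime and $1\le r<b$. For all but a proportion $o(1)$ of these
pairs, the equation $N=p+bp'$ is soluble in primes for all even $N\in(X/2,X]$
with $N\equiv r\pmod b$, apart from at most $(\log X)^{2+\epsilon}$ exceptions.
\end{enumerate}
\end{theo}

Taking $\theta=7/8$ in part (1), as we may by \cite{OA1}, we obtain a statement
without hypotheses.

\begin{Cor}
The number of even integers up to $X$ which are not the sum of a prime and a
product of exactly two primes is $\mathcal{O}(\log^{32}X)$.
\end{Cor}

All parts of Theorem~\ref{thm:Main} follow from an estimate for $\Delta(N;b)$ in
which $N$ runs over a completely arbitrary set. We write $L=\log X$, and
$b\sim A$ for $A<b\le2A$. Implied constants depend at most on $\theta$ and
$\epsilon$.

\begin{theo}
\label{thm:Sets}
Suppose that $H(\theta)$ holds, that $X$ is large, and that
$L\le A\le X^{(1-\theta)/20}$.
\begin{enumerate}
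\item For every set $\E$ of $K$ integers in $[1,X]$ we have
\[
\sum_{N\in\E}\Big|\sum_{b\sim A}\Lambda(b)\Delta(N;b)\Big|\ll
A^\epsilon X\Big(L(AK)^{1/2}+KL^{7/4}A^{(\theta-1)/2}\Big).
\]
\item Let $\theta=1/2$. For each $b\sim A$ let $\E_b$ be a set of integers in
$[1,X]$, and put
\begin{align*}
D_1&=\sum_{b\sim A}\Lambda(b)|\E_b|,\\
D_2&=\sum_{b\sim A}\Lambda(b)\,\#\{(N,N')\in\E_b^2:\ N\ne N',\ b\mid N-N'\}.
\end{align*}
Then
\[
\sum_{b\sim A}\Lambda(b)\sum_{N\in\E_b}|\Delta(N;b)|\ll
A^\epsilon X\Big(LD_1^{1/2}+L^{3/2}(D_2/A)^{1/2}\Big).
\]
\end{enumerate}
\end{theo}

We have not tried to optimize the powers of $L$. The method needs both averages:
it gives nothing for a single $N$, and nothing for the single coefficient $b=1$.
So it neither proves Conjecture~\ref{Con:E2} nor gives a polylogarithmic bound
for $E(X)$.

The new step is Lemma~\ref{Lem:Swap}, which uses the average over $b$ to replace
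the unknown set $\E$ by arithmetic progressions of length about $A$. The other
ideas are known. Applying the Cauchy--Schwarz inequality to a small prime factor
goes back to Daboussi and K\'atai \cite{Katai}. Bounding a short Dirichlet
polynomial pointwise and its cofactor in mean square is standard in work on
almost primes and multiplicative functions in short intervals \cite{MR,MT}. Mean
squares over short arcs are treated by a variant of Gallagher's lemma
\cite{Gal1}, as in \cite{BSP1,KPP}, and congruent pairs in $\E$ are counted as
in the larger sieve \cite{Gal2}.

\section{Proof of Theorem~\ref{thm:Sets}}

We use the circle method, and keep the hypotheses of Theorem~\ref{thm:Sets}
throughout this section. Write $e(\alpha)=e^{2\pi i\alpha}$, let $\|\alpha\|$ be
the distance from $\alpha$ to the nearest integer, and let $c_q(n)$ be
Ramanujan's sum.

Fix a smooth non-increasing function $\omega$ which equals $1$ on $(-\infty,1]$
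and $0$ on $[2,\infty)$, and put $w(x)=\omega(x/X)-\omega(2Ax/X)$. Then
$0\le w\le1$, we have $w=1$ on $[X/A,X]$, and $w$ is supported in $[X/(2A),2X]$.
Set
\begin{align*}
S(\alpha)&=\sum_m\Lambda(m)w(m)e(m\alpha),\\
B(\alpha)&=\sum_n\Lambda(n)w(An)e(n\alpha),\\
F(\alpha)&=\sum_{b\sim A}\Lambda(b)B(b\alpha).
\end{align*}
By Parseval's identity, the norms in $L^2(\R/\Z)$ satisfy
\begin{equation}
\label{eq:norms}
\|S\|_2^2\ll XL,\qquad\|B\|_2^2\ll XL/A.
\end{equation}
Put $Q=X^{(1-\theta)/6}$, so that $A^3\le Q^{9/10}$. The major arcs are the
disjoint arcs $|\alpha-a/q|\le Q/X$ with $q\le Q$ and $(a,q)=1$. We denote their
complement in $\R/\Z$ by $\mi$. For $\Phi\in L^2(\R/\Z)$ define
\[
\M(\Phi)=\max_{1\le v\le X/A}\ \int\limits_{\|v\alpha\|\le1/A}
|\Phi(\alpha)|^2\,d\alpha,
\]
where $v$ runs over integers and $\alpha$ over $\R/\Z$.

\begin{lemm}
\label{Lem:Swap}
For each $b\sim A$ let $\E_b$ be a set of integers in $[1,X]$, and define
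$D_1,D_2$ as in Theorem~\ref{thm:Sets}. Let
$C_b(\alpha)=\sum_{N\in\E_b}z_{b,N}e(-N\alpha)$ with $|z_{b,N}|\le1$. Then for
every $\Phi\in L^2(\R/\Z)$ we have
\[
\Big(\sum_{b\sim A}\Lambda(b)\int_0^1|B(b\alpha)C_b(\alpha)\Phi(\alpha)|\,
d\alpha\Big)^2\ll XL\log A\,\big(D_1\|\Phi\|_2^2+D_2\M(\Phi)\big).
\]
\end{lemm}
\begin{proof}
Define non-negative functions of period $1$ by
\[
\Psi_b(\xi)=\frac1b\sum_{j=0}^{b-1}\Big|C_b\Big(\frac{\xi+j}{b}\Big)\Big|^2,
\qquad
\Theta_b(\xi)=\frac1b\sum_{j=0}^{b-1}\Big|\Phi\Big(\frac{\xi+j}{b}\Big)\Big|^2,
\]
and put $\Psi=\sum_{a\sim A}\Lambda(a)\Psi_a$ and
$\Theta=\sum_{b\sim A}\Lambda(b)\Theta_b$. Substituting $\alpha=(\xi+j)/b$ and
applying the Cauchy--Schwarz inequality to the sum over $j$, we get
\[
\int_0^1|B(b\alpha)C_b(\alpha)\Phi(\alpha)|\,d\alpha\le
\int_0^1|B(\xi)|\,\Psi_b(\xi)^{1/2}\Theta_b(\xi)^{1/2}\,d\xi.
\]
The factor $|B(\xi)|$ no longer depends on $b$. We apply the Cauchy--Schwarz
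inequality to the sum over $b$ and then to the integral, and undo the
substitution in each $\Theta_b$. This bounds the left-hand side of the lemma by
\begin{equation}
\label{eq:swap}
\|B\|_2^2\int_0^1\Psi(\xi)\Theta(\xi)\,d\xi=
\|B\|_2^2\int_0^1|\Phi(\alpha)|^2\sum_{b\sim A}\Lambda(b)\Psi(b\alpha)\,d\alpha.
\end{equation}

Since $\Psi\ge0$, we can extend the last sum to all integers $b$. The function
$k(x)=3\big(\frac{\sin(\pi x/4)}{\pi x/4}\big)^2$ is non-negative and is at least
$1$ on $[1,2]$. Poisson summation gives
\[
\sum_{b\in\Z}k(b/A)e(b\xi)=12A\max(0,1-4A\|\xi\|).
\]
Moreover, summing over $j$ in the definition of $\Psi_a$ we find
\[
\Psi_a(\xi)=\sum_{\substack{N,N'\in\E_a\\ a\mid N-N'}}
z_{a,N}\overline{z_{a,N'}}\,e\Big(\frac{N'-N}{a}\,\xi\Big).
\]
Hence
\begin{align*}
\sum_{b\sim A}\Lambda(b)\Psi(b\alpha)
&\le\log(2A)\sum_{b\in\Z}k(b/A)\Psi(b\alpha)\\
&\le12A\log(2A)\sum_{a\sim A}\Lambda(a)
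\sum_{\substack{N,N'\in\E_a\\ a\mid N-N'}}
\mathbf{1}_{\|\alpha(N-N')/a\|\le1/A}.
\end{align*}
The terms with $N=N'$ have total weight $D_1$. The others have total weight
$D_2$, and in each of them $v=|N-N'|/a$ is an integer in $[1,X/A]$. Inserting
this into (\ref{eq:swap}) and using (\ref{eq:norms}) we obtain the lemma.
\end{proof}

To estimate $\M$ we pass to Dirichlet polynomials. The next two lemmas are
variants of standard results.

\begin{lemm}
\label{Lem:Mellin}
Let $\nu$ be a finite complex measure on $[1,4X]$, and let $T\ge1$. Then
\[
\int\limits_{|\eta|\le T/X}\Big|\int e(x\eta)\,d\nu(x)\Big|^2d\eta\ll
\int_\R\Big|\int x^{-1/2+it}\,d\nu(x)\Big|^2\frac{dt}{1+t^2/T^2}.
\]
\end{lemm}
\begin{proof}
By duality it suffices to bound $|\int g\,d\nu|^2$, where
$g(x)=\int\gamma(\eta)e(x\eta)\,d\eta$ and $\gamma$ is a unit vector in
$L^2[-T/X,T/X]$. In $L^2(\R)$ we have $\|g\|_2=1$ and $\|g'\|_2\le2\pi T/X$. The
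Schwartz function $h(y)=e^{y/2}g(e^y)\omega(e^y/(4X))$ therefore satisfies
$\|h\|_2\le1$ and $\|h'\|_2\ll T$. With $\hat h(t)=\int h(y)e^{-ity}dy$ this
means that $\int|\hat h(t)|^2(1+t^2/T^2)\,dt\ll1$. Now
\[
\int g\,d\nu=\int x^{-1/2}h(\log x)\,d\nu(x)
=\frac1{2\pi}\int_\R\hat h(t)\int x^{-1/2+it}\,d\nu(x)\,dt,
\]
and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

Put $\delta_\chi=1$ if the character $\chi$ is principal, and $\delta_\chi=0$
otherwise. We write $\widetilde W(s)=\int_0^\infty W(x)x^{s-1}dx$.

\begin{lemm}
\label{Lem:Explicit}
Let $W$ be a smooth function supported in $[1,Z]$ with $0\le W\le1$. Suppose
that the numbers $V_j=\int_\R|\frac{d^j}{dy^j}W(e^y)|\,dy$ satisfy
$V_0\ll\log A$, $V_1\ll1$ and $V_2\ll A$. Then for every character $\chi$ to a
modulus $v\le X$ and every real $t$ we have
\[
\sum_n\Lambda(n)\chi(n)W(n)n^{-1/2+it}=\delta_\chi\widetilde W(\tfrac12+it)
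+\mathcal{O}\big(Z^{\theta-1/2}\log A\,\log(X+|t|)\big).
\]
\end{lemm}
\begin{proof}
Replacing $\chi$ by the primitive character inducing it changes the sum by at
most $\sum_{p\mid v}\sum_{j\ge1}p^{-j/2}\log p\ll L$. So we may assume that
$\chi$ is primitive. The sum equals
\[
-\frac1{2\pi i}\int_{2-i\infty}^{2+i\infty}\frac{L'}{L}(s,\chi)\,
\widetilde W(s-\tfrac12+it)\,ds,
\]
and we move the path of integration to $\Re s=-1/2$. The pole at $s=1$ gives the
main term. Each zero $\rho$ that we pass, including a possible zero at $0$,
contributes $-\widetilde W(\rho-\frac12+it)$. For $\sigma\le\theta$, partial
integration gives
\[
|\widetilde W(\sigma-\tfrac12+i\tau)|\le
Z^{\theta-1/2}\min(V_0,\,V_1/|\tau|,\,V_2/\tau^2).
\]
Both the number of zeros with ordinate in $[\tau,\tau+1]$ and
$|\frac{L'}{L}(-\frac12+i\tau,\chi)|$ are $\mathcal{O}(\log(X+|\tau|))$, see
\cite[Chapters 15--19]{Dav}. So the zeros and the new integral contribute
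\[
\ll Z^{\theta-1/2}\Big(\log A\,\log(X+|t|)+
\sum_{j\ge1}\min\Big(\frac1j,\frac A{j^2}\Big)\log(X+|t|+j)\Big),
\]
which is of the stated size.
\end{proof}

\begin{lemm}
\label{Lem:Prog}
We have $\M(F\mathbf{1}_\mi)\ll XL^3A^{2\theta-2+\epsilon}$. If $\theta=1/2$, we
also have $\M(S\mathbf{1}_\mi)\ll XL^2A^{-1+\epsilon}$.
\end{lemm}
\begin{proof}
Fix $1\le v\le X/A$ and put $T=X/(vA)\ge1$. The set $\|v\alpha\|\le1/A$ consists
of the points $a/v+\eta$ with $a$ modulo $v$ and $|\eta|\le T/X$. Let
$P(\alpha)=\sum_nf(n)e(n\alpha)$ be either $S$ or $F$, and put accordingly
\[
f_0(x)=w(x)\qquad\text{or}\qquad
f_0(x)=\sum_{\substack{b\sim A\\(b,v)=1}}\frac{\Lambda(b)}{b}\,
w\Big(\frac{Ax}{b}\Big).
\]
In both cases $f$ and $f_0$ are supported in $[1,4X]$, and $f_0$ has total
variation $\mathcal{O}(1)$. Thus $I_0(\eta)=\int f_0(x)e(x\eta)\,dx$ satisfies
$I_0(\eta)\ll\min(X,|\eta|^{-1})$.

For a character $\chi$ modulo $v$, let $\nu_\chi$ be the measure with mass
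$f(n)\chi(n)$ at each integer $n$, minus $\delta_\chi f_0(x)\,dx$. Put
$\tau(\chi,a)=\sum_{r\bmod v}\chi(r)e(ar/v)$, and let $P_0$ be the part of $P$
with $(n,v)>1$. Orthogonality of characters gives
\begin{multline}
\label{eq:decomp}
P\Big(\frac av+\eta\Big)=P_0\Big(\frac av+\eta\Big)
+\frac{c_v(a)}{\varphi(v)}I_0(\eta)\\
+\frac1{\varphi(v)}\sum_{\chi}\tau(\overline\chi,a)\int e(x\eta)\,d\nu_\chi(x).
\end{multline}
We bound the mean square of the three terms separately.

For the first term we integrate over the whole circle. We have
$\sum\Lambda(n)^2\ll L^2$, where the sum is over $n\le2X$ with $(n,v)>1$. So
$\|P_0\|_2^2\ll L^2$ if $P=S$. Now let $P=F$. A prime has at most one power in
$(A,2A]$. Hence an integer has at most two representations as a product $bn$ of
prime powers with $b\sim A$, and the sum of $\Lambda(b)^2$ over $b\sim A$ with
$(b,v)>1$ is $\mathcal{O}(L\log A)$. Therefore
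\[
\|P_0\|_2^2\ll L\log A\cdot\|B\|_2^2+A\log A\cdot L^2\ll XL^2A^{-1}\log A.
\]
Both bounds are admissible.

In the second term we have $c_v(a)/\varphi(v)=\mu(q)/\varphi(q)$, where
$q=v/(a,v)$. Each divisor $q$ of $v$ arises from $\varphi(q)$ values of $a$. If
$a/v+\eta\in\mi$, then $q>Q$ or $|\eta|>Q/X$. So this term contributes at most
\[
\sum_{\substack{q\mid v\\q>Q}}\frac1{\varphi(q)}\int_\R|I_0(\eta)|^2d\eta+
\sum_{q\mid v}\ \int\limits_{|\eta|>Q/X}|I_0(\eta)|^2d\eta
\ll\frac{d(v)XL}{Q}\ll\frac XA,
\]
where $d(v)$ is the number of divisors of $v$.

For the third term, note that the functions $a\mapsto\tau(\overline\chi,a)$ are
orthogonal and that $\sum_a|\tau(\overline\chi,a)|^2=v\varphi(v)$. By
Lemma~\ref{Lem:Mellin} this term contributes
\begin{equation}
\label{eq:chars}
\ll\frac v{\varphi(v)}\sum_\chi\int_\R\Big|\int x^{-1/2+it}\,d\nu_\chi(x)\Big|^2
\frac{dt}{1+t^2/T^2}.
\end{equation}
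If $P=S$ and $\theta=1/2$, Lemma~\ref{Lem:Explicit} with $W=w$ shows that the
inner integral is $\mathcal{O}(\log A\log(X+|t|))$. Then (\ref{eq:chars}) is
$\mathcal{O}(vTL^2\log^2A)$. Since $vT=X/A$, this proves the second assertion.

If $P=F$, the inner integral factors as $U(\chi,t)V(\chi,t)$. Here, with
$w_A(y)=w(Ay)$,
\begin{align*}
U(\chi,t)&=\sum_{b\sim A}\Lambda(b)\chi(b)b^{-1/2+it},\\
V(\chi,t)&=\sum_n\Lambda(n)\chi(n)w_A(n)n^{-1/2+it}
-\delta_\chi\widetilde{w_A}(\tfrac12+it).
\end{align*}
Apply Lemma~\ref{Lem:Explicit} to a function $W$ which rises from $0$ to $1$ on
$[\lfloor A\rfloor,\lfloor A\rfloor+1]$ and falls back to $0$ on
$[\lfloor2A\rfloor,\lfloor2A\rfloor+1]$. Estimating the main term by one partial
integration, we get
\begin{equation}
\label{eq:U}
U(\chi,t)\ll A^{\theta-1/2}\log A\,\log(X+|t|)+\frac{\delta_\chi A^{1/2}}{1+|t|}.
\end{equation}
Lemma~\ref{Lem:Explicit} also gives $V(\chi,t)\ll X^{\theta-1/2}\log^2(X+|t|)$,
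and we have $v/\varphi(v)\ll\log L\le\log A$. So the second term in (\ref{eq:U})
contributes $\ll AX^{2\theta-1}L^5\ll X/A$ to (\ref{eq:chars}).

For the first term in (\ref{eq:U}) we use the mean value theorem
\cite[Theorem~6.4]{Mon},
\[
\sum_{\chi\bmod v}\int_{-T'}^{T'}\Big|\sum_{n\le Y}a_n\chi(n)n^{it}\Big|^2dt
\ll(vT'+Y)\sum_{n\le Y}|a_n|^2\qquad(T'\ge1).
\]
As $w_A$ is supported in $[X/(2A^2),2X/A]$, we have
$\sum_n\Lambda(n)^2w_A(n)^2/n\ll L\log A$. Plancherel's theorem gives
$\int_\R|\widetilde{w_A}(\frac12+it)|^2dt\ll X/A$. Hence
\[
\sum_\chi\int_{|t|\le2^jT}|V(\chi,t)|^2dt\ll2^j\,\frac{XL\log A}{A}\qquad(j\ge0).
\]
Splitting the range of $t$ dyadically, we see that the first term in
(\ref{eq:U}) contributes
\[
\ll A^{2\theta-1}\log^3A\sum_{j\ge0}\frac{(L+j)^2}{4^j}\cdot2^j\,
\frac{XL\log A}{A}\ll XL^3A^{2\theta-2}\log^4A
\]
to (\ref{eq:chars}). This proves the first assertion.
\end{proof}

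The major arcs can be evaluated for each $b$ and $N$ separately.

\begin{lemm}
\label{Lem:Major}
For $b\sim A$ and $1\le N\le X$ we have
\[
\Delta(N;b)=\int_\mi S(\alpha)B(b\alpha)e(-N\alpha)\,d\alpha
+\mathcal{O}\Big(\frac{XL^2}{A^2}\Big).
\]
\end{lemm}
\begin{proof}
The integral over the whole circle counts the solutions of $m+bn=N$ with weight
$\Lambda(m)\Lambda(n)w(m)w(An)$. We have $w(m)w(An)=1$ unless $m<X/A$ or
$n<X/A^2$, which happens for $\mathcal{O}(X/A^2)$ solutions. So this integral is
$G(N;b)+\mathcal{O}(XL^2/A^2)$.

By $H(\theta)$ and the explicit formula \cite[Chapter 19]{Dav} we have
$\psi(x;q,r)=x/\varphi(q)+\mathcal{O}(X^\theta L^2)$ for $x\le2X$, $q\le Q$ and
$(r,q)=1$. Put $I(\eta)=\int w(x)e(x\eta)\,dx$, so that
$I(\eta)\ll\min(X,|\eta|^{-1})$. For $\alpha=a/q+\eta$ on a major arc, partial
summation gives
\begin{align*}
S(\alpha)&=\frac{\mu(q)}{\varphi(q)}I(\eta)+\mathcal{O}(Q^2X^\theta L^2),\\
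B(b\alpha)&=\frac{c_q(b)}{\varphi(q)}\,\frac1AI\Big(\frac{b\eta}{A}\Big)
+\mathcal{O}(Q^2X^\theta L^2).
\end{align*}
The major arcs have measure $\mathcal{O}(Q^3/X)$, and $Q^5X^\theta=X/Q$. Up to
an error $\mathcal{O}(XL^2/Q)$ they therefore contribute
\[
\sum_{q\le Q}\frac{\mu(q)c_q(b)c_q(N)}{\varphi(q)^2}\ \cdot\
\frac1A\int\limits_{|\eta|\le Q/X}I(\eta)I\Big(\frac{b\eta}A\Big)e(-N\eta)\,d\eta.
\]
By Fourier inversion the second factor is
\[
\int w(Ay)w(N-by)\,dy+\mathcal{O}\Big(\frac X{AQ}\Big)
=\frac Nb+\mathcal{O}\Big(\frac X{A^2}\Big).
\]
Since $|c_q(b)c_q(N)|\le b\cdot(q,N)$, extending the sum over $q$ to infinity
changes the first factor by $\ll Ad(N)Q^{-19/20}\ll A^{-2}$. The completed sum is
\[
\prod_p\Big(1-\frac{c_p(b)c_p(N)}{(p-1)^2}\Big)=\Sing(N;b)\ll L,
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Sets}]
For part (1), let $z_N$ be the sign of $\sum_{b\sim A}\Lambda(b)\Delta(N;b)$,
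and put $C(\alpha)=\sum_{N\in\E}z_Ne(-N\alpha)$. By Lemma~\ref{Lem:Major} and
(\ref{eq:norms}), the sum to be estimated is
\begin{equation}
\label{eq:reduce}
\int_\mi S(\alpha)F(\alpha)C(\alpha)\,d\alpha+\mathcal{O}\Big(\frac{KXL^2}A\Big)
\ll(XLJ)^{1/2}+\frac{KXL^2}A,
\end{equation}
where $J=\int_\mi|F(\alpha)C(\alpha)|^2d\alpha$. The last term is admissible
because $A\ge L$.

We apply Lemma~\ref{Lem:Swap} with $\E_b=\E$ and $C_b=C$ for all $b$, and with
$\Phi=FC\mathbf{1}_\mi$. Since $\sum_{b\mid h}\Lambda(b)=\log h$, we have
\begin{equation}
\label{eq:D}
D_1\ll AK,\qquad D_2\le K^2L.
\end{equation}
Further, $\|\Phi\|_2^2=J$ and $\M(\Phi)\le K^2\M(F\mathbf{1}_\mi)$. By the
definition of $F$,
\[
J\le\sum_{b\sim A}\Lambda(b)\int_0^1|B(b\alpha)C(\alpha)\Phi(\alpha)|\,d\alpha.
\]
Lemmas~\ref{Lem:Swap} and \ref{Lem:Prog} now give
\[
J^2\ll A^\epsilon XL\big(AKJ+K^4XL^4A^{2\theta-2}\big),
\]
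and hence
\[
J\ll A^\epsilon X\big(AKL+K^2L^{5/2}A^{\theta-1}\big).
\]
Inserting this into (\ref{eq:reduce}) proves part (1).

For part (2), let $z_{b,N}$ be the sign of $\Delta(N;b)$, and define $C_b$ as in
Lemma~\ref{Lem:Swap}. By Lemma~\ref{Lem:Major} the sum to be estimated is
\[
\sum_{b\sim A}\Lambda(b)\int_\mi S(\alpha)B(b\alpha)C_b(\alpha)\,d\alpha
+\mathcal{O}\Big(\frac{D_1XL^2}{A^2}\Big).
\]
By Lemma~\ref{Lem:Swap} with $\Phi=S\mathbf{1}_\mi$ and Lemma~\ref{Lem:Prog},
the square of the first term is
\[
\ll A^\epsilon XL\big(D_1XL+D_2XL^2/A\big),
\]
as required. Finally, $\E_b$ contains at least $|\E_b|^2/b$ ordered pairs that
are congruent modulo $b$. Thus
$D_1^2\ll A\sum_{b\sim A}\Lambda(b)|\E_b|^2\ll A^2(D_1+D_2)$. The error term is
therefore $\mathcal{O}(XL^2A^{-1}(D_1+D_2)^{1/2})$, which is admissible because
$A\ge L$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Main}}

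In this section $X$ is large and $N\in(X/2,X]$ is even, so that $\Sing(N)\gg1$.
Parts (1) to (3) follow by summing over dyadic ranges the bounds obtained for
such $N$. We write $\epsilon'$ for the exponent called $\epsilon$ in
Theorem~\ref{thm:Sets}.

Let $L^3\le A\le X^{(1-\theta)/20}$. The integers $b\sim A$ with $(b,N)>1$
satisfy $\sum\Lambda(b)\le L$. If $b\sim A$ is a prime not dividing $N$, then
$\Sing(N;b)=\Sing(N)(1+\mathcal{O}(1/A))$, and for every prime power $b$ we have
$\Sing(N;b)\le2\Sing(N)$. So the prime number theorem gives
\begin{equation}
\label{eq:mainterm}
\sum_{b\sim A}\Lambda(b)\Sing(N;b)\frac Nb=
\Sing(N)N\Big(\log2+\mathcal{O}\Big(\frac1{\log A}\Big)\Big).
\end{equation}
We have $G(N;b)\ll XL/A$, and the terms in which $m$ or $n$ is not prime
contribute $\mathcal{O}(X^{1/2}L)$ to $G(N;b)$. Hence
\begin{equation}
\label{eq:primes}
\sum_{b\sim A}\Lambda(b)G(N;b)=
\sum_{\substack{p_1+p_2p_3=N\\p_2\sim A}}\log p_1\log p_2\log p_3
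+\mathcal{O}(XLA^{-1/2}).
\end{equation}

We first prove parts (1) and (2). Take $A=L^{\kappa+\epsilon/2}$. Let $\E$ be
the set of $N$ for which the sum on the right of (\ref{eq:primes}) is empty, and
put $K=|\E|$. By (\ref{eq:mainterm}) and (\ref{eq:primes}) we have
$|\sum_{b\sim A}\Lambda(b)\Delta(N;b)|\gg X$ for every $N\in\E$. Part (1) of
Theorem~\ref{thm:Sets} gives
\[
K\ll A^{\epsilon'}\big(L(AK)^{1/2}+KL^{7/4}A^{(\theta-1)/2}\big).
\]
If $\theta=1/2$, part (2) of that theorem together with (\ref{eq:D}) gives
\[
K\ll A^{\epsilon'}\big(L(AK)^{1/2}+KL^2A^{-1/2}\big).
\]
Use the first inequality for $\kappa=7/(2-2\theta)$ and the second for
$\kappa=4$. In each case the last term contributes $o(K)$ if $\epsilon'$ is
small enough, and then
\[
K\ll A^{1+2\epsilon'}L^2\ll L^{\kappa+2+\epsilon}.
\]
Since $2A\le(\log N)^{\kappa+\epsilon}$ and there are $\mathcal{O}(L)$ dyadic
ranges, parts (1) and (2) follow.

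Next we prove part (3). Put $\delta=\min(\epsilon/2,(1-\theta)/20)$ and
$c=8/(1-\theta)$, and consider the values $A=2^j$ with $L^c\le A\le X^\delta$.
Let $K$ be the number of $N$ with
\begin{equation}
\label{eq:bad}
\Big|\sum_{b\sim A}\Lambda(b)\Delta(N;b)\Big|>\frac XL.
\end{equation}
Theorem~\ref{thm:Sets} with $\epsilon'=(1-\theta)/8$ gives
$K/L\ll A^{1/16}L(AK)^{1/2}+KL^{-5/4}$, so that $K\ll A^{9/8}L^4$. After
discarding $\mathcal{O}(X^\epsilon)$ integers $N$, we may therefore assume that
(\ref{eq:bad}) fails for all these $A$.

Let $R_j(N)$ be the number of solutions of $p_1+p_2p_3=N$ with $p_2\sim A=2^j$.
There are $\mathcal{O}(X/A)$ solutions with $p_1<X/A$ or $p_3<X/A^2$. All others
satisfy $p_2<p_3$ and
\[
\frac1{\log p_1\log p_2\log p_3}=\frac1{L^2j\log2}
\Big(1+\mathcal{O}\Big(\frac1j+\frac jL\Big)\Big).
\]
As $A\ge L^{16}$, we obtain from (\ref{eq:mainterm}) and (\ref{eq:primes}) that
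\[
R_j(N)=\Sing(N)\frac N{L^2}
\Big(\frac1j+\mathcal{O}\Big(\frac1{j^2}+\frac1L\Big)\Big),
\]
and the same formula holds if only the solutions with $p_2\le p_3$ are counted.
The sum over $j$ is $\Sing(N)NL^{-2}(\log L+\mathcal{O}(\log\log L))$.

The remaining solutions with $p_2\le p_3$ have $p_2\le2L^c$ or
$X^\delta<p_2\le N^{1/2}$. A prime $p_2$ dividing $N$ gives at most one
solution. Any other prime $p_2\le N^{1/2}$ gives
$\mathcal{O}(\Sing(N)N/(p_2L^2))$ solutions, by the upper bound sieve
\cite[Theorem~3.12]{HR}. The sum of $1/p_2$ over the two remaining ranges is
$\mathcal{O}(\log\log L)$, and part (3) follows.

Finally we prove part (4). Put $k=\lceil L^{2+\epsilon}\rceil$, and let $n$ be
the number of pairs $(b,r)$ with at least $k$ exceptions. Choose exactly $k$
exceptions for each such pair, and let $\E_b$ be the set of those chosen for the
prime $b$. If $b$ is not prime, let $\E_b$ be empty. Then $D_1\ll nk\log A$ and
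$D_2\ll nk^2\log A$. For $N\in\E_b$ we have $G(N;b)\ll X^{1/2}L$ and
$\Sing(N;b)\gg1$, so $|\Delta(N;b)|\gg X/A$. Part (2) of Theorem~\ref{thm:Sets}
gives
\[
\frac{nk}A\ll A^{\epsilon'}\big(L(nk)^{1/2}+L^{3/2}k(n/A)^{1/2}\big),
\]
that is,
\[
n\ll A^{2+2\epsilon'}\Big(\frac{L^2}k+\frac{L^3}A\Big)\ll
A^{2+2\epsilon'}L^{-\epsilon}.
\]
For small $\epsilon'$ this is $o(A^2/\log A)$, whereas the total number of pairs
is $\gg A^2/\log A$. This completes the proof of the theorem.

The Corollary is part (1) with $\theta=7/8$, for which $\kappa+3=31$.

\end{document}
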